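# Essential surfaces for almost all knots and homology spheres

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that Neuwirth's conjecture holds for almost all knots, in the sense of random bridge presentations. In fact, for each integer $r$, the probability that such a knot has a Neuwirth surface of slope $r$ tends to one. We also show that a random homology sphere of genus $g\geq3$ is Haken, and contains any prescribed number of disjoint, non-parallel, closed incompressible surfaces, with probability tending to one. Both results hold for every choice of generators.

*Keywords:* essential surface, Neuwirth conjecture, boundary slope, Haken manifold, random walk.
*Subject classification:* 57K10, 57K30, 60B15.

## 1. Introduction

This paper is about the essential surfaces found in a typical knot exterior and in a typical homology sphere. Write $E(K)$ for the exterior of a knot $K\subset S^3$. A *Neuwirth surface* for $K$ is a closed connected surface in $S^3$ which contains $K$ as a non-separating curve and meets $E(K)$ in an essential surface. The two boundary curves of the latter have an integral slope, called the slope of the Neuwirth surface. Neuwirth [N] conjectured that every nontrivial knot has such a surface.

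To say what is typical we follow Dunfield and Thurston [DT]. Let $\Sigma$ be a closed surface bounding handlebodies $V$ and $W$, or a sphere with $2b$ holes bounding the exteriors $V$ and $W$ of two trivial $b$-string tangles. Let $\mu$ be a finitely supported probability measure on the mapping class group of $\Sigma$, and let $w_n$ be a product of $n$ independent elements with law $\mu$. Reglue $W$ to $V$ by $w_n$. We consider two cases.

1. $\Sigma$ is a bridge sphere, $b\geq3$, and the support of $\mu$ generates the mapping class group as a semigroup. The result is a *random $b$-bridge link* $K_n$ (see [IM]). For large $n$ it is a knot with probability bounded away from zero. Conditioning on this event gives a *random $b$-bridge knot*.
2. $\Sigma$ is a Heegaard surface of $S^3$ of genus $g\geq3$, and the support of $\mu$ generates the Torelli group as a semigroup. The result is a *random homology sphere* $M_n$.

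Neuwirth's conjecture is known for alternating knots [A], hence for 2-bridge knots, and for Montesinos knots and several other classes described by diagrams [OR]. It is open in general; see [K] for a recent discussion. By [CS] every nontrivial knot exterior contains a separating essential surface with boundary, but neither its slope nor its number of boundary curves is controlled. An essential non-orientable spanning surface yields a Neuwirth surface, but there is a hyperbolic knot which bounds none [D].

As for closed surfaces, Eudave-Muñoz [E] constructed essential meridional surfaces for tunnel number one knots, and deduced that a closed manifold of Heegaard genus 2 can contain arbitrarily many disjoint, non-parallel incompressible surfaces. Maher [M] proved that $M_n$ is hyperbolic, with a Heegaard splitting of large distance, with probability tending to one. Large distance does not decide whether a manifold is Haken. Li [L] found non-Haken examples, while Sisto [S] found Haken homology spheres by imposing conditions along a whole path joining the two disk sets in the curve complex.

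Our results are the following.

**Theorem 4.2.** *Let $b\geq3$ and let $r$ be an integer. With probability tending to one, a random $b$-bridge knot has a Neuwirth surface of slope $r$. If $r$ is even, it also bounds an essential non-orientable spanning surface of slope $r$.*

**Theorem 4.3.** *Let $g\geq3$ and $k\geq1$. With probability tending to one, a random homology sphere of genus $g$ is Haken, and contains $k$ disjoint, non-parallel, closed incompressible surfaces.*

So the phenomenon discovered in [E] is the usual one among homology spheres. The genera of these surfaces must tend to infinity with $n$, by [M] and [Har].

Each knot has only finitely many boundary slopes [Hat], and yet each integer is a boundary slope of almost every knot. Suppose that surgery along a boundary slope $r$ gives an irreducible non-Haken manifold. Then, by [CGLS, 2.0.3], some closed incompressible surface in $E(K)$ stays incompressible after every surgery at distance greater than one from $r$. This gives:

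**Corollary.** *Fix a finite set of integers. With probability tending to one, all but at most two of the corresponding surgeries on a random $b$-bridge knot are Haken or reducible.*

We do not settle Neuwirth's conjecture for all knots, and we do not treat non-integral slopes.

The difficulty in both theorems is that an essential surface has to cross the whole random gluing, which contains every finite word somewhere. We let homology carry the surface across almost all of it. Cut the gluing at a place where a certain fixed word appears. Below and above that place take incompressible surfaces dual to cohomology classes, and join them by an explicit surface. We know almost nothing about the first two surfaces, but we can locate their $\partial$-compressing disks, independently of their genus (Lemma 2.3). This is enough to show that the union is incompressible (Theorem 2.2). The resulting conditions on the gluing are open (§3), so a random walk meets them (§4).

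All 3-manifolds are compact and orientable. A one-sided surface is called essential if the frontier of its regular neighborhood is essential. Curves in $\Sigma$ are simple, essential and non-peripheral, and $\mathcal{PML}$ is the space of projective measured laminations of $\Sigma$. The set of curves in $\Sigma$ which bound disks in $V$ is denoted by $\mathcal D(V)$.

## 2. Construction of essential surfaces

Let $Y$ be a 3-manifold, possibly disconnected, and let $R\subset\partial Y$ be a compact subsurface. Let $\mathcal Q\subset Y$ be a properly embedded two-sided surface, transverse to $\partial R$, whose sides are called lower and upper. Assume that every component of $\mathcal Q$ meets $R$, and that none is a disk with boundary in $R$. The components of $Y$ cut along $\mathcal Q$ are the *pieces*.

The components of $\partial\mathcal Q\cap R$ are the *edges* of $\mathcal Q$, and the remaining parts of $\partial \mathcal Q$ are its *cusps*. An arc in $\mathcal Q$ is *essential* if its ends lie on edges and it is not parallel into an edge. Isotopies of arcs keep the ends on edges. Two essential arcs *cross* if they cannot be isotoped to be disjoint.

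A *lower disk* is a disk in a piece whose boundary consists of an arc in $R$ and an essential arc on the lower side of $\mathcal Q$. The latter arc is its *base*, and is called a *lower arc*. Upper disks and upper arcs are defined in the same way.

The first lemma uses saddles as in [HT]. A closely related fact about disks in $I$-bundles appears in [MS].

**Lemma 2.1.** *Let $P$ be a component of $\mathcal Q$. Let $E$ be a disk properly embedded in $P\times[-1,1]$, whose boundary consists of $m$ essential arcs in the bottom, $m$ essential arcs in the top, and $2m$ vertical arcs. If $m=1$, the bottom and top arcs are isotopic in $P$. If $m\geq2$ and any one of the bottom or top arcs is set aside, then among the others there are a bottom arc and a top arc which do not cross.*

*Proof.* Make the height function on $E$ Morse, with distinct critical values. The regular levels consist of arcs and of circles which are null-homotopic in $P$. So the isotopy class of a level arc changes only at a saddle where two level arcs meet. The two arcs just below such a saddle and the two just above it are disjoint in $P$, up to isotopy.

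These saddles are the interior vertices of a tree, whose edges are the families of level arcs and whose leaves are the $2m$ given arcs. Each interior vertex has two descending and two ascending edges. If $m=1$ the tree is a single edge. If $m\geq2$, it has either one interior vertex, or two which are each adjacent to three leaves. In both cases some vertex is adjacent to a bottom leaf and a top leaf, neither of which was set aside. ∎

The next theorem is a version, for $\partial$-compressing disks, of the strong irreducibility arguments of Casson–Gordon [CG] and Scharlemann–Thompson [ST].

**Theorem 2.2.** *Suppose that:*

1. *each piece is irreducible, and the parts of its boundary coming from $\mathcal Q$ and from $R$ are each incompressible in it;*
2. *each component of $\mathcal Q$ either has neither lower nor upper arcs, or has both, and in that case each of its lower arcs crosses each of its upper arcs.*

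*Then $R$ is incompressible in $Y$.*

*Proof.* Take a maximal collection $\mathcal E$ of disjoint lower and upper disks in which no two bases on the same side are isotopic. If a component $P$ of $\mathcal Q$ has a lower disk, then it has one in $\mathcal E$. Otherwise surgery along innermost circles and outermost arcs would move that disk off $\mathcal E$ without changing its base. The same holds for upper disks.

Let $N$ be a regular neighborhood of $\mathcal Q\cup\mathcal E$. Its component containing $P$ is a product $P\times[-1,1]$. This meets $R$ in the product of the edges with $[-1,1]$, together with subsurfaces $S^\pm\subset P\times\{\pm1\}$ which are neighborhoods of the edges and the bases. The rest of the surfaces $P\times\{\pm1\}$ forms the frontier $J$ of $N$.

If a component of $J$ is a disk with boundary in $R$, then by (1) it cuts off a ball lying outside $N$. Add that ball to $N$ and that disk to $S^\pm$. We now have the following properties.

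- Each component of $S^\pm$ contains an edge, so $J$ is incompressible by (1).
- Each essential arc of $P$ contained in $S^-$ is a lower arc, and each one contained in $S^+$ is an upper arc.
- By maximality, no disk outside $N$ is bounded by an essential arc of $J$ and an arc in $R$.

Suppose that $R$ compresses, and choose a compressing disk $D$ meeting $J$ in as few components as possible. The usual surgeries show that $D\cap J$ consists of arcs essential in $J$. Let $E$ be an outermost subdisk of $D$, or $D$ itself if $D\cap J=\emptyset$. By (1) and the third property, $E$ lies in some $P\times[-1,1]$. Its boundary meets $J$ in at most one arc.

By an isotopy away from $J$, minimize the intersection of $\partial E$ with the edges of $P\times\{\pm1\}$. Suppose that an arc of $\partial E$ in $P\times\{\pm1\}$ were inessential. The disk it cuts off would contain no cusp and no circle of $\partial J$. Then either the arc could be pushed across an edge, or the arc $\partial E\cap J$ would be inessential in $J$. For the same reason, and since $\partial D$ is essential in $R$, the curve $\partial E$ must meet the edges. So Lemma 2.1 applies. Set aside the arc which meets $J$, if there is one.

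If $m\geq2$, or if $E$ misses $J$, we get a lower arc and an upper arc which do not cross, contrary to (2).

In the remaining case $m=1$ and, say, the bottom arc $x$ meets $J$. Then $x$ is isotopic to an upper arc. By (2), $P$ has lower disks, so $S^-$ contains an essential arc $z$. Now $x\cap S^-$ consists of two segments, each starting on an edge. If $z$ meets one of them, surger $z$ along the initial part of that segment, up to the first intersection point. One of the two resulting arcs is essential; it lies in $S^-$ and meets $x$ fewer times. So some lower arc is disjoint from $x$, again contrary to (2). ∎

Now let $V$ be a handlebody or the exterior of a trivial tangle, with $\Sigma\subset\partial V$ as in §1. Let $c\subset\Sigma$ be a co-oriented non-separating curve in the first case, and a family of $b$ disjoint co-oriented arcs pairing the holes in the second. Assume that the class dual to $c$ extends to $H^1(V)$.

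Take the preimage of a point under a suitable map $V\to S^1$, compress it, and discard closed components. This gives a co-oriented incompressible surface $F\subset V$ with $F\cap\Sigma=c$. In the tangle case, $F$ meets the annulus around each string in one spanning arc. We call $F$ a *cap* for $c$.

Let $Q$ be $\Sigma$ cut along $c$. Define lower disks for $Q$ in $V$ cut along $F$, with $R$ the two sides of $F$. An essential arc in $Q$ is *returning* if its ends lie both on the positive side of $c$ or both on the negative side. The *arcs of* a curve $d$ are the components of $d\cap Q$, when $d$ is in minimal position with $c$.

**Lemma 2.3.** *Suppose that no curve of $\mathcal D(V)$ can be isotoped off $c$. Then $Q$ is incompressible in $V$, and there is $d\in\mathcal D(V)$ such that:*

1. *some arc of $d$ is a lower arc;*
2. *every lower arc is returning, and can be isotoped off some returning arc of $d$.*

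*Proof.* The incompressibility of $Q$ is immediate. Choose $d\in\mathcal D(V)$ meeting $c$ in the fewest points, and let it bound a disk $D$ meeting $F$ only in arcs. An outermost arc in $D$ proves (1).

Let $E$ be a lower disk with base $x$. It touches only one side of $F$, say the positive one, so $x$ is returning. Assign heights to the components of $D-F$, increasing by one each time we cross $F$ in the positive direction. A component $\Delta$ of least height touches only the negative side of $F$. So any arc $\beta$ of $d$ in $\partial\Delta$ is returning.

Put $x$ in minimal position with $d$, and remove the circles of $E\cap D$. We claim that $x$ misses $\beta$. If not, an arc of $E\cap\Delta$ starts at a point of $x\cap\beta$. It cannot end on $F$, because $E$ and $\Delta$ touch opposite sides of $F$. So both its ends lie on $x$. It follows that some outermost arc of $E\cap D$ in $E$ cuts off a subdisk disjoint from $F$.

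Surgery on $D$ along this subdisk gives two disks. Their boundaries are essential, by minimal position, and together they meet $c$ exactly as often as $d$ does. This contradicts the choice of $d$. ∎

## 3. Neuwirth surfaces and closed incompressible surfaces

Let $\delta$ be an arc of a curve $d$. Every lamination close to $d$ in $\mathcal{PML}$ has a leaf which follows $d$ for a long time. So there is a nonempty open set $U(\delta)\subset\mathcal{PML}$ in which every curve has an arc isotopic to $\delta$.

Suppose first that $\Sigma$ is a sphere with $2b$ holes. A *labeling* marks $b$ holes with $+$ and the others with $-$. An oriented knot with bridge sphere $\Sigma$ determines a labeling, by the directions in which it crosses the sphere.

**Theorem 3.1.** *Let $b\geq3$. For each labeling and each integer $r$ there are nonempty open sets $U^-,U^+\subset\mathcal{PML}$ with the following property. Let $K$ be an oriented knot with bridge decomposition $E(K)=V\cup_\Sigma W$ and with the given labeling. If $\mathcal D(V)\subset U^-$ and $\mathcal D(W)\subset U^+$, then $K$ has a Neuwirth surface of slope $r$. If $r$ is even, $K$ also bounds an essential non-orientable surface of slope $r$.*

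*Proof.* Choose disjoint arcs $c_0=a_1\cup\dots\cup a_b$ pairing holes of opposite labels, and let $Q_0$ be $\Sigma$ cut along $c_0$. It is planar, with one boundary circle for each $a_i$, made of two edges and two cusps.

Call an essential arc *long* if it is not parallel into $\partial Q_0$. A returning arc which is not long has both ends on one side of some $a_i$, and cuts off a disk containing the other side. Call it a *loop at $a_i$*. No arc of a closed curve is a loop, for otherwise the curve would have more ends on one side of $a_i$ than on the other.

**The open sets.** Choose $m\geq2b$ and integers $k_1,\dots,k_m$ with $|k_j|\geq2$ and with sum $r$. If $r$ is even, choose them so that every $k_j$ is $\pm2$. Read the indices of the arcs $a_i$ modulo $b$.

We define arc systems $c_j$ inductively, keeping the names $a_i$ for their arcs and writing $Q_j$ for $\Sigma$ cut along $c_j$. Take a curve $\kappa_j$ which meets $c_{j-1}$ in a single point, lying on $a_j$. Let $c_j$ be the image of $c_{j-1}$ under $k_j$ Dehn twists supported in an annulus $A_j$ around $\kappa_j$. Then $\kappa_j$ gives long arcs
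$$\alpha_j\subset Q_{j-1},\qquad \alpha_j'\subset Q_j,$$
each joining the two sides of $a_j$. Each of them crosses the loops at $a_j$.

We choose $\kappa_{j+1}$ so that $\alpha_{j+1}$ crosses $\alpha_j'$. For this it is enough that $\alpha_{j+1}$ separate the $j$-th boundary circle from a boundary circle lying on the far side of $\alpha'_j$.

There is a long arc $\delta\subset Q_0$, which is an arc of a closed curve, such that:

$(*)$ there are no long arcs $\beta,x$ for which consecutive terms of $\delta,\beta,x,\alpha_1$ do not cross.

For $b\geq4$, take the image of $\alpha_1$ under a high power of a pseudo-Anosov map of $Q_0$; it is far from $\alpha_1$ in the arc graph [MM]. For $b=3$, take its image under many Dehn twists about the first boundary circle of the pair of pants $Q_0$. A long arc which misses $\delta$ or $\alpha_1$ has an end on that circle, and disjoint arcs ending there have bounded relative twisting. This gives $(*)$.

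Put $U^-=U(\delta)$. Define $U^+$ in the same way, from $Q_m$ and $\alpha_m'$.

**The surface.** Write $E(K)=V\cup(\Sigma\times[0,m])\cup W$. With suitable co-orientations, each $c_j$ is dual to the linking number with $K$. So there are caps $F^-\subset V$ for $c_0$ and $F^+\subset W$ for $c_m$. Let $X$ be a regular neighborhood of the union of $F^-$, $F^+$ and the sets
$$\big(c_{j-1}\times[j-1,j-\tfrac12]\big)\ \cup\ \big(A_j\times\{j-\tfrac12\}\big)\ \cup\ \big(c_j\times[j-\tfrac12,j]\big),\qquad 1\leq j\leq m.$$
Let $S$ be the frontier of $X$, and let $Y$ be the closure of $E(K)-X$.

The set $X\cap\partial E(K)$ is an annulus of integral slope. Its core is homologous to the sum of the cycles $c_j-c_{j-1}$. If $e_j=\pm1$ is the algebraic intersection number of $\kappa_j$ with $c_j$, this cycle is $k_je_j\kappa_j$, and $\kappa_j$ links $K$ exactly $e_j$ times. Hence, with the appropriate convention for the direction of twisting, the slope is $\sum k_j=r$.

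The levels $\Sigma\times\{j\}$ meet $X$ in rectangles. They cut it into the products $F^\pm\times I$, neighborhoods of vertical strips $a_i\times[j-1,j]$, and one solid torus with core $\kappa_j$ for each $j$. On the boundary of this solid torus, the two level rectangles and the two rectangles in $\partial E(K)$ form an annulus which winds $|k_j|$ times. The complementary annulus lies in $S$.

This annulus joins the two components of $\partial S$, and $S$ has no closed components. So $S$ is connected. Also $\chi(S)=2\chi(X)\leq2(b-m)<0$. If every $k_j$ is $\pm2$, the solid tori are $I$-bundles over Möbius bands, and $X$ is a neighborhood of a non-orientable spanning surface.

In a knot exterior, a connected two-sided incompressible surface with boundary and negative Euler characteristic is essential. Joining $\partial S$ to $K$ by two annuli will then give the Neuwirth surface. So it remains to show that $S$ is incompressible in $X$ and in $Y$.

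For $X$, apply Theorem 2.2 with $\mathcal Q$ the level rectangles. Condition (1) is clear. There are no lower or upper arcs. In a product piece, an essential arc of a rectangle joins different components of the part of $S$ in that piece. In a solid torus, a lower or upper disk would meet exactly once a curve which winds $|k_j|\geq2$ times.

**Incompressibility in $Y$.** The levels meet $Y$ in the surfaces $Q_j$. Undoing the twist in the upper half of $\Sigma\times[j-1,j]$ identifies the part of $Y$ between $Q_{j-1}$ and $Q_j$ with
$$Y_j=(Q_{j-1}\times I)-(\text{an open tube around }\alpha_j\times\{\tfrac12\}).$$
We cannot use the $Q_j$ directly, because a loop may be a lower arc of $Q_0$ and may miss $\alpha_1$. We modify the levels so that each loop is postponed until an arc crosses it.

Let $\Lambda\subset\{1,\dots,b\}$ be the set of those $i$ for which some loop $\ell_i$ at $a_i$ is a lower arc of $Q_0$. Choose disjoint lower disks $E_i$ with these bases. The arc $a_i$ is unchanged up to level $i-1$. So we can extend $E_i$ to that level by the vertical rectangle $\ell_i\times[0,i-1]$.

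For each $i\in\Lambda$ and each $j\leq i-2$, $\partial$-compress $Q_j$ along the part of this disk lying below it. Use nested neighborhoods of the disk, so that the resulting surfaces are disjoint. Do the same from the end $W$; since $m\geq2b$, the two modifications do not interfere. Call the resulting surfaces $Q_j'$, and let $\mathcal Q$ be their union. By symmetry we need only discuss the first modification. There, $Q_j'$ is $Q_j$ cut along the loops $\ell_i$ with $i\geq j+2$. It consists of a main component and some small rectangles.

The part of $Y$ between $Q'_{j-1}$ and $Q'_j$ is obtained from $Y_j$ by two operations:

- cut along the vertical rectangles over the loops $\ell_i$ with $i\geq j+2$, and count the new faces as part of $S$;
- if $j+1\in\Lambda$, count a band around $\ell_{j+1}$ in the bottom as part of $S$.

In this region $S$ consists of disks, annuli parallel to boundary circles of $Q_{j-1}$, and one annulus containing the tube. The core of the last annulus meets once the vertical disk under the tube. So all of these are incompressible. The levels are incompressible, and the pieces are irreducible. Together with Lemma 2.3 for the pieces in $V$ and $W$, this gives condition (1) of Theorem 2.2.

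To find the lower and upper arcs, project this region to $Q_{j-1}$. The base of any lower or upper disk is homotopic, relative to its ends, into the graph formed by the edges, the arc $\alpha_j$, and the loops $\ell_i$ with $i\geq j+1$. The arc $\alpha_j$ and the two edges it joins form a component of this graph, which is a tree. Each other component is an edge, with at most one loop attached. It follows that:

- the only upper arc of $Q'_{j-1}$ is $\alpha_j$;
- the only lower arcs of $Q'_j$ are $\alpha_j'$ and possibly $\ell_{j+1}$.

The vertical disks under and over the tube show that $\alpha_j$ and $\alpha'_j$ do occur. Since $\alpha_{j+1}$ crosses both $\alpha_j'$ and $\ell_{j+1}$, condition (2) holds at all interior levels.

Finally consider $Q_0'$. Its lower arcs are lower arcs of $Q_0$, so they are returning. In particular the small rectangles have none, and those of the main component are long arcs or loops at $a_1$. The loops at $a_1$ cross $\alpha_1$.

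Let $d\in\mathcal D(V)\subset U(\delta)$ be given by Lemma 2.3. A long lower arc $x$ can be isotoped off a returning arc $\beta$ of $d$. This $\beta$ is long and does not cross $\delta$. By $(*)$, $x$ crosses $\alpha_1$.

We must also see that $Q'_0$ has a lower arc. By Lemma 2.3, $Q_0$ has a lower disk with long base. Surgery along an outermost arc of intersection with some $E_i$ either preserves the isotopy class of the base, since $Q_0$ is incompressible, or splits the base into two arcs, one of which is long. So some lower disk with long base misses all the $E_i$, and it is a lower disk for $Q_0'$.

Thus (2) holds, and $S$ is incompressible in $Y$. ∎

Now let $\Sigma$ be closed.

**Theorem 3.2.** *Let $g\geq3$ and $k\geq1$, and let $v,v'\in H_1(\Sigma)$ be primitive classes. There are nonempty open sets $U^-,U^+\subset\mathcal{PML}$ with the following property. Let $M=V\cup_\Sigma W$ be a Heegaard splitting such that $v$ vanishes in $H_1(V)$ and $v'$ vanishes in $H_1(W)$. If $\mathcal D(V)\subset U^-$ and $\mathcal D(W)\subset U^+$, then $M$ contains $k$ disjoint closed connected incompressible surfaces, of distinct genera, all at least $2$.*

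*Proof.* For a subsurface $P$, let $d_P$ be the distance in its arc and curve graph. A *chain* is a sequence of nonempty multicurves $C_0,\dots,C_m$, with $m$ even, such that:

- consecutive terms are disjoint, and their union is non-separating;
- for $0<j<m$, each essential arc in $\Sigma-C_j$ which misses $C_{j-1}$ crosses each one which misses $C_{j+1}$.

For single curves, the second condition holds if $d_{\Sigma-C_j}(C_{j-1},C_{j+1})\geq4$. Chains will give surfaces made of horizontal subsurfaces and vertical annuli, as in [S].

We build a chain of single curves $\gamma_0,\dots,\gamma_m$ from left to right, starting with $[\gamma_0]=v$. To make a distance large, we move the newest curve by a high power of a pseudo-Anosov map of the relevant subsurface.

For $j=1,3,\dots,2k-3$ we choose $\gamma_{j+1}$ in a special way. In $P=\Sigma-\gamma_j$ take curves $\sigma_0=\gamma_{j-1},\sigma_1,\dots,\sigma_{10}$, where consecutive curves are disjoint and together do not separate $P$, and where each $d_{P-\sigma_i}(\sigma_{i-1},\sigma_{i+1})$ is very large. Put $\gamma_{j+1}=\sigma_{10}$.

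By the bounded geodesic image theorem [MM], a geodesic all of whose vertices meet a subsurface has uniformly bounded projection to it. Inductively, then, every geodesic from $\sigma_0$ to $\sigma_{i+1}$ in the curve graph of $P$ passes through $\sigma_i$. So the $\sigma_i$ form a geodesic, and $d_P(\gamma_{j-1},\gamma_{j+1})\geq4$.

From $\gamma_{2k-2}$, continue by a path of positive even length to a curve of class $v'$, with consecutive curves disjoint and jointly non-separating. At each vertex in turn, apply to all later curves a high power of a pseudo-Anosov map of the complement of that vertex. We take these maps to be products of twists about separating curves, so homology classes do not change. The result is a chain with $[\gamma_m]=v'$.

For $j=1,3,\dots,2k-3$, the *detour* at $j$ replaces the term $\gamma_j$ by
$$\sigma_1\cup\gamma_j,\ \ \sigma_2,\ \ \sigma_3\cup\gamma_j,\ \ \dots,\ \ \sigma_8,\ \ \sigma_9\cup\gamma_j.$$
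After any number of detours we still have a chain. At $\gamma_{j\pm1}$ the neighboring term still contains $\gamma_j$. At each new term the arcs to be compared lie in $P-\sigma_i$, and miss $\sigma_{i-1}$ and $\sigma_{i+1}$ respectively.

Let $U^-=U(\delta)$, where $\delta\subset\Sigma-\gamma_0$ is an arc of a closed curve with $d_{\Sigma-\gamma_0}(\delta,\gamma_1)\geq5$. Define $U^+$ likewise, from $\gamma_m$ and $\gamma_{m-1}$.

The hypotheses on homology give caps $F^-\subset V$ for $\gamma_0$ and $F^+\subset W$ for $\gamma_m$. They are connected, and they are not disks. Given one of our chains $C_0,\dots,C_l$, write $M=V\cup(\Sigma\times[0,l])\cup W$. Let $X$ be a regular neighborhood of the union of $F^-$, $F^+$ and the following sets:

- for even $j$, the annuli $C_j\times([j-1,j+1]\cap[0,l])$;
- for odd $j$, the product of $[j-\frac12,j+\frac12]$ with the complement of an open neighborhood of $C_j$.

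Then $S=\partial X$ meets level $j$ in two copies of $C_j$. Between levels $j-1$ and $j$ it consists of one horizontal sheet $\Sigma-(C_{j-1}\cup C_j)$ and vertical annuli. It is connected, and
$$\chi(S)=2\chi(F^-)+2\chi(F^+)+l\,\chi(\Sigma).$$

Apply Theorem 2.2 to $M$ cut along $S$, with $\mathcal Q$ coming from the levels. Condition (1) holds, because the caps and the sheets are incompressible, and by Lemma 2.3.

The annuli between the two copies of $C_j$ have no lower or upper arcs. In $V$ or $W$, a spanning arc joins different components of $S$. In a product region, a spanning arc and a path in the sheet form a loop which meets a curve of $C_j$ algebraically once, and so is not null-homotopic.

The other component of level $j$ is $\Sigma-C_j$. For $j<l$ it has upper arcs, namely the essential arcs lying under the next sheet. Every upper arc is homotopic into that sheet, so it can be isotoped off $C_{j+1}$. The same holds for lower arcs and $C_{j-1}$ when $j>0$. Thus the definition of a chain gives (2) for $0<j<l$.

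At level $0$, Lemma 2.3 shows that lower arcs exist and are within distance $2$ of $\delta$. Upper arcs are within distance $1$ of $\gamma_1$. So they cross. Level $l$ is symmetric. Hence $S$ is incompressible.

Finally, for $0\leq i<k$, let $X_i$ come from the chain which takes the first $i$ detours. After rescaling heights, the part of $X_i$ belonging to the detour at $j$ fits inside the product over $\Sigma-\gamma_j$ which it replaces. So we can arrange that $X_{i+1}\subset\operatorname{int}X_i$. The surfaces $\partial X_i$ are then disjoint, and they have different negative Euler characteristics. ∎

## 4. Random knots and random homology spheres

Let $G$ be the group generated by the support of $\mu$, in either of the two cases of §1. The fixed points of its pseudo-Anosov elements are dense in $\mathcal{PML}$. Fix a curve $s$. We use two known facts, which also hold for the reflected walk, whose steps are the inverses of those of $w_n$.

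(A) Almost surely $w_ns$ converges in $\mathcal{PML}$ to a minimal, filling, uniquely ergodic lamination. The law of the limit has no atoms ([KM]; see also [M, §2]).

(B) The closures of $\mathcal D(V)$ and $\mathcal D(W)$ in $\mathcal{PML}$ have measure zero for this law ([M, §3] for handlebodies, [IM] for trivial tangles).

After regluing, the two disk sets are $\mathcal D(V)$ and $w_n\mathcal D(W)$.

**Lemma 4.1.** *Let $U_i^-,U_i^+$, for $1\leq i\leq p$, be nonempty open subsets of $\mathcal{PML}$. With probability tending to one there are $u_1,\dots,u_p\in G$, all inducing the same permutation of the holes, such that*
$$u_i^{-1}\mathcal D(V)\subset U_i^-\quad\text{and}\quad u_i^{-1}w_n\mathcal D(W)\subset U_i^+\quad\text{for all } i.$$

*Proof.* Let $|\cdot|$ denote length in a fixed hyperbolic metric. The function $I(x,y)=i(x,y)/(|x||y|)$ is continuous on $\mathcal{PML}\times\mathcal{PML}$, so it is bounded by some constant $C$. Since intersection number is invariant, every mapping class $w$ and curve $d$ satisfy
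$$I(w^{-1}s,w^{-1}d)\;I(d,ws)=\frac{I(s,d)\,I(w^{-1}d,s)\,|s|^2}{|w^{-1}s|\,|ws|}\leq\frac{C^2|s|^2}{|w^{-1}s|\,|ws|}.$$

By (A) and (B), almost surely $|w_ts|\to\infty$, while $I(d,w_ts)$ is bounded away from zero for large $t$, uniformly in $d\in\mathcal D(V)$. Therefore
$$\sup_{d\in\mathcal D(V)}I(w_t^{-1}s,w_t^{-1}d)\longrightarrow0 .$$

Let $\eta>0$, and let $\xi$ be a fixed point of a pseudo-Anosov map. By (A) for the reflected walk, $\xi$ has an open neighborhood $O'$ such that $w_t^{-1}s\in O'$ has probability less than $\eta/2$ for large $t$. Since $I(\xi,\cdot)$ vanishes only at $\xi$, there is a smaller neighborhood $O$ such that $I$ is bounded away from zero on $O\times(\mathcal{PML}-O')$. Hence
$$\Pr\big(w_t^{-1}\mathcal D(V)\text{ meets }O\big)<\eta\quad\text{for all large }t.$$
Exchanging the walk and the reflected walk gives the same statement for $w_t\mathcal D(W)$.

Choose pseudo-Anosov elements $f_1,\dots,f_{2p}\in G$ which fix every hole and whose $4p$ fixed points are distinct. Choose them so that the repelling point of $f_{2i-1}$ lies in $U_i^-$ and the attracting point of $f_{2i}$ lies in $U_i^+$.

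Take disjoint neighborhoods $O_j^+$ and $O_j^-$ of the attracting and repelling points, with $O_{2i-1}^-\subset U_i^-$ and $O_{2i}^+\subset U_i^+$, small enough for the two estimates above. Pass to powers, so that $f_j^{\pm1}$ maps the complement of $O_j^\mp$ into $O_j^\pm$. Write $f_1\cdots f_{2p}$ as a word of length $L$ in the support of $\mu$.

Consider the multiples $t$ of $L$ between $n/3$ and $2n/3$. Call $t$ *marked* if the $L$ steps after time $t$ spell this word. Call a marked time *good* if $w_t^{-1}\mathcal D(V)$ misses $O_1^+$ and $w_{t+L}^{-1}w_n\mathcal D(W)$ misses $O_{2p}^-$. If $t$ is good, then the elements $u_i=w_tf_1\cdots f_{2i-1}$ have the required properties.

The number of marked times is binomial, with mean $m_n\to\infty$. So it exceeds $m_n/2$ with probability tending to one. The two further conditions on $t$ are independent of its being marked. So, for large $n$, the expected number of marked times which are not good is at most $2\eta m_n$. By Markov's inequality, the probability that there is no good time is at most $4\eta+o(1)$. Since $\eta$ was arbitrary, the lemma follows. ∎

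**Theorem 4.2.** *Let $b\geq3$ and let $r$ be an integer. With probability tending to one, a random $b$-bridge knot has a Neuwirth surface of slope $r$. If $r$ is even, it also bounds an essential non-orientable spanning surface of slope $r$.*

*Proof.* Whether $K_n$ is a knot depends only on the permutation which $w_n$ induces on the holes. For large $n$ this permutation is nearly equidistributed in the symmetric group, or in a coset of the alternating group. Both cosets contain permutations which give knots. So the probability of obtaining a knot is bounded away from zero, and the conclusion of Lemma 4.1 still holds after conditioning on this event.

Apply that lemma to the pairs of open sets given by Theorem 3.1, one pair for each labeling. Orient $K_n$. Each $u_i$ gives a description of the same knot with disk sets $u_i^{-1}\mathcal D(V)$ and $u_i^{-1}w_n\mathcal D(W)$. The labeling is the same in all these descriptions, because the $u_i$ induce the same permutation. Take the index $i$ which belongs to this labeling, and apply Theorem 3.1. ∎

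**Theorem 4.3.** *Let $g\geq3$ and $k\geq1$. With probability tending to one, a random homology sphere of genus $g$ is Haken, and contains $k$ disjoint, non-parallel, closed incompressible surfaces.*

*Proof.* Let $v$ and $v'$ be the classes of non-separating curves in $\mathcal D(V)$ and $\mathcal D(W)$. Let $U^\pm$ be given by Theorem 3.2, and let $u$ be given by Lemma 4.1. Both $u$ and $w_n$ act trivially on $H_1(\Sigma)$. So $v$ and $v'$ vanish, respectively, in the handlebodies with disk sets $u^{-1}\mathcal D(V)$ and $u^{-1}w_n\mathcal D(W)$.

Theorem 3.2 now gives $k$ disjoint incompressible surfaces in $M_n$. No two are parallel, since their genera differ. Finally, $M_n$ is irreducible with probability tending to one [M]. ∎

**Remark.** The last proof does not use that the initial splitting is one of $S^3$. The same conclusion holds for a random Torelli regluing of any Heegaard splitting of genus at least 3 of a closed 3-manifold.
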